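\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Counter-examples for cluster values]{The cluster value theorem:\\
counter-examples on smooth pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cluster value theorem for bounded holomorphic functions, which holds on strongly pseudoconvex domains, fails on smooth bounded pseudoconvex domains in $\C^2$.

In each of two examples, a bounded holomorphic function is continuous at a boundary point, yet its Gelfand transform fills a disc on the fiber over that point. The boundary of the second domain contains no analytic disc.
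\end{abstract}
\maketitle

\section{Introduction}

Our aim is to answer, in the negative, the cluster value problem for smooth bounded pseudoconvex domains.

Let $D\subset\C^n$ be a bounded domain and let $x\in\overline D$. The fiber $\M_x$ is the set of characters of $H^\infty(D)$ that agree with evaluation at $x$ on the coordinate functions. The cluster set $\Cl(f,x)$ of $f\in H^\infty(D)$ is the set of limits of $f$ along sequences in $D$ tending to $x$. Writing $\hat f(\chi)=\chi(f)$, one always has $\Cl(f,x)\subset\hat f(\M_x)$. The cluster value problem asks whether
\begin{equation}\label{E:cv}
\hat f(\M_x)=\Cl(f,x).
\end{equation}
This identity would follow from a corona theorem for $D$, but it asks for less, since it concerns one function at a time. It was proved by Schark \cite{Sc} for the disc, and by Gamelin \cite{G1}, \cite{G2} for plane domains and their products. McDonald \cite{M} obtained the following.
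\medskip

{\em If $D$ is a smooth bounded strongly pseudoconvex domain, then \eqref{E:cv} holds for all $f\in H^\infty(D)$ and all $x\in\overline D$.}
\medskip

The problem has since been studied in Banach spaces, beginning with \cite{ACGLM}. The authors of \cite{CGMS} record that they know of no domain on which \eqref{E:cv} fails. For smooth bounded domains that are only pseudoconvex, Hakim and Sibony \cite{HS} proved that every character of $A(D)=H^\infty(D)\cap C(\overline D)$ is evaluation at a point of $\overline D$. So \eqref{E:cv} holds on such domains when $f$ is continuous on all of $\overline D$.

We show that strong pseudoconvexity cannot be weakened to pseudoconvexity in McDonald's theorem, and that continuity on $\overline D$ cannot be weakened to continuity near $x$ in the last statement. Both of our domains have the form
\begin{equation}\label{E:D}
D=\{(z,w)\in\C^2:\ |w|^2e^{2\varphi(z)}+\beta(z)<1\},
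\end{equation}
with $\varphi$ and $\beta$ smooth and subharmonic. Thus they have plurisubharmonic defining functions.

On the first domain (Theorem \ref{T:1}) there is an $f\in H^\infty(D)$ that is continuous on $\overline D$ away from one torus in $bD$. For every $x$ in an open subset of $bD$ disjoint from this torus, $\Cl(f,x)$ is a point, while $\hat f(\M_x)$ contains a disc. It follows that Gamelin's localization theorem for fibers \cite{G1} does not extend to these domains, and that an additive Cousin problem with bounded data need not have a bounded solution.

The first domain has a Levi-flat piece of boundary. The boundary of the second (Theorem \ref{T:2}) contains no analytic disc, and the same failure still occurs on a set of positive surface measure. One cannot go on to require Catlin's property (P); see Proposition \ref{P:2}.

The proof runs as follows. We rescale $D$ in the normal direction by a sequence of large factors. Each rescaled domain contains a model: the product of a Riemann surface with a half-plane, in which the half-planes over certain points have been lengthened. On the model, ``evaluation'' at a point well beyond the boundary makes sense as an almost multiplicative functional. We transport these functionals to $D$ and pass to the limit. The result is a character that lies over a boundary point but is not governed by the values of functions near that point.

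The closest earlier work is that of Sibony. In \cite{S1} he used a subharmonic weight with many narrow wells to force all bounded holomorphic functions on a non-smooth Hartogs domain to extend. Smooth domains containing such configurations at a sequence of small scales were used against the corona theorem in \cite{S2} and \cite{FS}, and against uniform estimates for $\overline\partial_b$ in \cite{Be}. Hartogs domains that have no boundary discs and yet fail (P) go back to \cite{S3}. We use all three ideas. What must be added is a single function, continuous at $x$, that detects a character over $x$. The failure of the corona theorem does not by itself supply one.

\section{Almost multiplicative functionals; the model domain $D_0$}\label{S:2}

Let $G\subset\C$ be a bounded domain, with universal covering $\pi:\widetilde G\to G$. Let $U$ be a relatively compact subdomain whose boundary $\Gamma$ is a finite union of disjoint circles. Let $d\geq1$ be a function on $\Gamma$ that is constant on each circle, and let $h$ be its harmonic extension to $U$. The model domain is
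$$
D_0=\widetilde G\times\{\zeta\in\C:\ \re\zeta<0\}.
$$

For a finite set $E\subset\Gamma$, consider the holomorphic functions $F$ on $D_0$ such that $F(p,\cdot)$ extends holomorphically to $\{\re\zeta<d(a)\}$ whenever $\pi(p)=a\in E$. Let $\|F\|$ be the supremum of $|F|$ over $D_0$ and over all these larger half-planes. The functions with $\|F\|<\infty$ form an algebra $\A(E)$, which contains $1$ and $e^\zeta$.

The next statement is a quantitative form of the classical argument for separately holomorphic functions (see \cite{Si}).

\begin{Prop}\label{P:1}
Given $0<\epsilon\leq1$, there are a finite set $E\subset\Gamma$ and a number $A\geq1$ with the following property. Whenever $\pi(p)=z_0\in U$ and $0\leq t\leq h(z_0)-2$, there is a linear functional $\Lambda$ on $\A(E)$ such that
\begin{itemize}
\item[(a)] $\Lambda(1)=1$ and $|\Lambda(e^\zeta)-e^t|\leq\epsilon$;
\item[(b)] $|\Lambda(F)|\leq A\,\sup\{|F(p,\zeta)|:\ \re\zeta<0,\ |\zeta|\leq A\}$;
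\item[(c)] $|\Lambda(F_1F_2)-\Lambda(F_1)\Lambda(F_2)|\leq\epsilon\,\|F_1\|\,\|F_2\|$;
\item[(d)] $\|\Lambda\|\leq2$.
\end{itemize}
\end{Prop}

\begin{proof}
Put $M=\max d$, $R=M^2$ and $\theta=1-1/(R+M)$. Fix an integer $n\geq1$ so large that
\begin{equation}\label{E:n}
4\sum_{l>n}(l+1)\theta^l\leq\epsilon,
\end{equation}
and so that the Taylor polynomial of degree $n$ of $e^\zeta$ at $-R$ is within $\epsilon$ of $e^\zeta$ on $[0,M]$. Let $\delta$ be the distance from $\Gamma$ to $\C\setminus G$. Choose $E$ so that each point of $\Gamma$ is within $\frac{\delta}{2}(R+M)^{-n}$ of a point of $E$ on the same circle.

For $F\in\A(E)$ and $q\in\widetilde G$ write $F(q,\zeta)=\sum_l c_l(q)(\zeta+R)^l$, and define
$$
\Lambda(F)=\sum_{l=0}^n c_l(p)(t+R)^l .
$$
Then (a) holds. Cauchy's inequalities on the disc $|\zeta+R|<R$ give (b), with $A=2R+\sum_{l\leq n}(1+M/R)^l$.

Now suppose that $\|F\|\leq1$, and set
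$$
s_l(z)=\sup\{|c_l(q)|:\ \pi(q)=z\}.
$$
The $c_l$ are holomorphic on $\widetilde G$. By Cauchy's inequalities, $s_l\leq1$ on $G$, and $s_l(a)\leq(R+d(a))^{-l}$ for $a\in E$. The Schwarz lemma, applied on each sheet over a disc in $G$, shows that $s_l$ is continuous and that
$$
|s_l(z)-s_l(a)|\leq 2|z-a|/\delta\qquad\text{if } a\in\Gamma,\ |z-a|<\delta .
$$
By the choice of $E$ we therefore have $s_l\leq2(R+d)^{-l}$ on $\Gamma$, for $l\leq n$.

The function $\log s_l$ is upper semicontinuous and is locally a supremum of subharmonic functions. Hence it is subharmonic or identically $-\infty$. If $\omega$ is harmonic measure for $U$ at $z_0$, it follows that
$$
s_l(z_0)\leq2b^{-l}\quad(l\leq n),\qquad\text{where}\quad \log b=\int_\Gamma\log(R+d)\,d\omega .
$$
Using $\log(1+y)\geq y-y^2/2$ for $y\geq 0$, and then $e^y\geq1+y$, we find
$$
b\geq R\Big(1+\frac{h(z_0)}{R}-\frac{M^2}{2R^2}\Big)\geq R+h(z_0)-1 .
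$$
Since $t\leq h(z_0)-2$ and $h\leq M$, this gives $(t+R)/b\leq\theta$. Thus
\begin{equation}\label{E:coef}
|c_l(p)|(t+R)^l\leq2\theta^l,\qquad l\leq n .
\end{equation}

The difference $\Lambda(F_1)\Lambda(F_2)-\Lambda(F_1F_2)$ is the sum of the products of the $l$-th term of $\Lambda(F_1)$ and the $l'$-th term of $\Lambda(F_2)$, over $l,l'\leq n$ with $l+l'>n$. So (c) follows from \eqref{E:coef} and \eqref{E:n}.

Finally, $\|\Lambda\|$ is finite by (b). As in \cite{J}, taking $F_1=F_2$ in (c) gives $\|\Lambda\|^2\leq\|\Lambda\|+1$, and hence (d).
\end{proof}

\section{The first counter-example}\label{S:3}

Fix a smooth function $\kappa$ on $\mathbb R$ with $\kappa=0$ on $(-\infty,1]$, with $\kappa',\kappa''>0$ on $(1,\infty)$, and with $\kappa(4)=1$. In \eqref{E:D} we take $\beta(z)=\kappa(|z|^2)$. The function $\varphi$ will be smooth and subharmonic on $|z|<3$, with $-1\leq\varphi\leq0$. Then $D$ is connected, and $|z|\leq2$, $|w|<3$ on $\overline D$.

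The defining function $\rho=|w|^2e^{2\varphi}+\beta-1$ has non-vanishing gradient on $bD$: either $w\neq0$ there, or $w=0$ and $|z|=2$. Its complex Hessian is
\begin{equation}\label{E:levi}
e^{2\varphi}\,|dw+2w\varphi_z\,dz|^2+\big(2|w|^2e^{2\varphi}\varphi_{z\bar z}+\beta_{z\bar z}\big)|dz|^2\ \geq\ 0 .
\end{equation}
So $D$ is a smooth bounded pseudoconvex domain.

We first describe the wells from which $\varphi$ is built. Fix a smooth radial function of integral $1$ on $\C$ that is positive on the open unit disc and zero elsewhere. For $|a|<1$ and $0<\eta<1$, let $\ell_{a,\eta}$ be the corresponding mollification of $\log(|z-a|/4)$ at scale $\eta$. It is a smooth subharmonic function, increasing in $|z-a|$, and
\begin{equation}\label{E:ell}
\ell_{a,\eta}(z)\geq\log\frac{|z-a|}{4},\quad\text{with equality outside the disc } B(a,\eta).
\end{equation}
Also $\ell_{a,\eta}\leq0$ on $|z|\leq3$, and $\Delta\ell_{a,\eta}>0$ on $B(a,\eta)$. Its minimum $\ell_{a,\eta}(a)$ equals $\log\eta$ plus a constant.

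Let $E$ be a finite subset of the unit disc, with numbers $d(a)\geq1$ given for $a\in E$. Let $0<r<1$ be such that the discs $B(a,r)$ are disjoint. For a large integer $q$, define $\eta_a<r$ by $\ell_{a,\eta_a}(a)=-q\,d(a)$, and put
\begin{equation}\label{E:u}
u=\frac1q\sum_{a\in E}\big(\ell_{a,r}+\ell_{a,\eta_a}\big).
\end{equation}
The functions $\ell_{a,r}$ are bounded below independently of $q$, and $\ell_{a,\eta_a}=\ell_{a,r}$ outside $B(a,r)$. So if $q$ is large enough, then on $|z|\leq3$ we have
\begin{equation}\label{E:well}
\left\{
\begin{array}{l}
u\leq0,\quad\text{and}\quad u(a)\leq-d(a)\ \text{ for } a\in E;\\[3pt]
u\geq-d(a)-1\ \text{ on } B(a,r);\\[3pt]
u\geq-1\ \text{ outside the discs } B(a,r).
\end{array}
\right.
\end{equation}

We now construct $\varphi$ and $f$ in stages. Let $R_j=\frac12+2^{-j}$ for $j\geq1$, and put
$$
G_j=\{|z|<R_j\},\qquad U_j=\{|z|<\tfrac12(R_j+R_{j+1})\}.
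$$
Start with $A_0=k_0=q_0=1$ and $P_0=0$. At stage $j\geq1$ make the following choices, in this order.

\begin{itemize}
\item[(i)] Choose $M_j\geq j+1$ with $e^{2-M_j}\leq2^{-j-10}/A_{j-1}$. Let $d_j=M_j$ on the boundary of $U_j$.

\item[(ii)] Apply Proposition \ref{P:1} to $G_j$, $U_j$, $d_j$ and $\epsilon=1/j$. This gives a set $E_j$ and a number $A_j$, which we may take to be at least $A_{j-1}$.

\item[(iii)] Choose $r_j$ so that the closed discs $\overline B(a,r_j)$, $a\in E_j$, are disjoint and lie in $R_{j+1}<|z|<R_j$. We call the $B(a,r_j)$ the {\em discs of stage $j$}. Let $u_j$ be a function \eqref{E:u}, with $q=q_j$, that satisfies \eqref{E:well} for $E_j$, $d_j$ and $r_j$.

\item[(iv)] Choose a multiple $k_j$ of $k_{j-1}q_{j-1}$ so large that
\begin{equation}\label{E:k1}
k_j^{-1}\|u_j\|_{C^j(|z|\leq3)}\leq 2^{-j}/k_{j-1}
\end{equation}
and
\begin{equation}\label{E:k2}
k_j\geq3jA_j^2\Big(1+\sup_{|z|,|w|\leq3}|\partial_wP_{j-1}|\Big).
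\end{equation}

\item[(v)] Define the polynomials
$$
Q_j(z)=\prod_{i<j}\ \prod_{a\in E_i}\Big(\frac{z-a}{4}\Big)^{2k_j/(k_iq_i)},
\qquad
f_j=e^{-M_j}\,w^{k_j}Q_j(z),
$$
and $P_j=P_{j-1}+f_j$. The exponents are integers by (iv).
\end{itemize}

Finally set
$$
\varphi=\sum_{j\geq1}\frac{u_j}{k_j},\qquad f=\sum_{j\geq1}f_j .
$$
By \eqref{E:k1}, $\varphi$ is smooth and subharmonic on $|z|<3$, and $-1\leq\varphi\leq0$. Let $D$ be the resulting domain \eqref{E:D}.

\begin{Thm}\label{T:1}
The function $f$ belongs to $H^\infty(D)$, and it is continuous on $\overline D$ except possibly on the torus $bD\cap\{|z|=\frac12\}$. For every $x\in bD\cap\{|z|<\frac12\}$,
\begin{equation}\label{E:main}
\Cl(f,x)=\{f(x)\},\qquad \hat f(\M_x)\supset\{f(x)+\alpha:\ |\alpha|\leq e^{-3}\}.
\end{equation}
\end{Thm}

Take such an $x$ with first coordinate $0$, and let $g=f-f(x)-e^{-3}$. Put $D'=D\cap\{|z|<\frac12\}$ and $D''=D\cap\{|z|>\frac14\}$.

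\begin{Cor}\label{C:1}
The function $g$ is bounded away from zero on $D'$. Nevertheless:
\begin{itemize}
\item[(1)] some character in $\M_x$ does not extend to a character of $H^\infty(D')$;
\item[(2)] the equation $zg_1+gg_2=1$ has no solution $g_1,g_2\in H^\infty(D)$;
\item[(3)] the bounded holomorphic function $1/(zg)$ on $D'\cap D''$ is not of the form $g'-g''$ with $g'\in H^\infty(D')$ and $g''\in H^\infty(D'')$.
\end{itemize}
\end{Cor}

\section{Proof of Theorem \ref{T:1}}\label{S:4}

We begin with the size of $f_j$. Let $\varphi_{j-1}=\sum_{i<j}u_i/k_i$. By \eqref{E:ell} we have $\log|Q_j|\leq k_j\varphi_{j-1}$. Equality holds on $G_j$, which misses the discs of the earlier stages. By \eqref{E:k1},
$$
-1\leq k_j\sum_{i>j}u_i/k_i\leq0\qquad\text{on } |z|\leq 3.
$$
Hence
\begin{equation}\label{E:low}
k_j\varphi\geq\log|Q_j|+u_j-1\qquad\text{on } |z|\leq3,
\end{equation}
while
\begin{equation}\label{E:up}
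k_j\varphi\leq\log|Q_j|+u_j\qquad\text{on } G_j .
\end{equation}

On $\overline D$ we have $|w|\leq e^{-\varphi(z)}$, so \eqref{E:low} gives $|f_j|\leq e^{1-M_j-u_j}$. By \eqref{E:well} and (i), it follows that on $\overline D$
\begin{equation}\label{E:f}
|f_j(z,w)|\leq
\begin{cases}
e^{2+d_j(a)-M_j}&\text{if } z\in B(a,r_j),\ a\in E_j,\\[2pt]
2^{-j-10}/A_{j-1}&\text{if $z$ is in no disc of stage $j$.}
\end{cases}
\end{equation}
The discs of all the stages are mutually disjoint, and $d_j\leq M_j$. Thus $\sum|f_j|\leq e^2+1$ on $\overline D$, and $f\in H^\infty(D)$ by Montel's theorem.

A point with $|z|\neq\frac12$ has a neighborhood that meets only finitely many of the discs, and the series converges uniformly on the part of $\overline D$ over that neighborhood. This proves the assertion about continuity, and with it the first half of \eqref{E:main}.

Now fix $x=(z_0,w_0)\in bD$ with $|z_0|<\frac12$, and let $h_j$ be the harmonic extension of $d_j$ to $U_j$. We shall use only the following facts about $z_0$: for every $j$,
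\begin{equation}\label{E:z0}
z_0\in U_j,\qquad z_0\ \text{is in no disc of stage } j,\qquad h_j(z_0)\geq M_j-1 .
\end{equation}
Let $0<|\alpha|\leq e^{-3}$, and put $t_j=M_j+\log|\alpha|$. Then $0\leq t_j\leq h_j(z_0)-2$ for all large $j$. For these $j$, pick $p_j\in\widetilde G_j$ over $z_0$, and let $\Lambda_j$ be the functional of Proposition \ref{P:1} for $p_j$ and $t_j$.

We next define the scaling. Since $Q_j$ has no zeros on $G_j$, there is a holomorphic function $\sigma_j$ on $\widetilde G_j$ with
$$
\sigma_j^{k_j}\cdot(Q_j\circ\pi)=\alpha/|\alpha| .
$$
After multiplying $\sigma_j$ by a $k_j$-th root of unity, we may suppose that the argument of $w_j=\sigma_j(p_j)$ differs from that of $w_0$ by $O(1/k_j)$. Moreover $|w_j|=e^{-\varphi_{j-1}(z_0)}$ increases to $e^{-\varphi(z_0)}=|w_0|$. Therefore
\begin{equation}\label{E:wj}
(z_0,w_j)\in\overline D,\qquad w_j\to w_0 .
\end{equation}
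Put
$$
\tau_j(q,\zeta)=\big(\pi(q),\ \sigma_j(q)\,e^{\zeta/k_j}\big),\qquad q\in\widetilde G_j,\ \zeta\in\C .
$$
If $(z,w)=\tau_j(q,\zeta)$, then $\beta(z)=0$, and \eqref{E:up} gives
$$
\big(|w|e^{\varphi(z)}\big)^{k_j}\leq e^{\re\zeta+u_j(z)} .
$$
So $\tau_j(q,\zeta)\in D$ whenever $\re\zeta<-u_j(\pi(q))$. By \eqref{E:well} this covers the whole model domain, as well as the half-planes $\re\zeta<d_j(a)$ over the points $a\in E_j$. Thus $F\mapsto F\circ\tau_j$ is a homomorphism of norm $1$ from $H^\infty(D)$ into $\A(E_j)$.

Define $\chi_j(F)=\Lambda_j(F\circ\tau_j)$. By (d) these functionals are uniformly bounded on $H^\infty(D)$, so the sequence has a weak-$*$ cluster point $\chi$. By (a) and (c), with $\epsilon=1/j$, the functional $\chi$ is a character. We claim that
\begin{equation}\label{E:claim}
\chi\in\M_x\qquad\text{and}\qquad\chi(f)=f(x)+\alpha .
\end{equation}

If $\re\zeta<0$ and $|\zeta|\leq A_j$, then $|e^{\zeta/k_j}-1|\leq A_j/k_j$. So (a) and (b) show that, for every $F\in H^\infty(D)$ and every constant $c$,
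\begin{equation}\label{E:loc}
|\chi_j(F)-c|\leq A_j\sup|F(z_0,w)-c|,
\end{equation}
the supremum being over those $w$ with $(z_0,w)\in D$ and $|w-w_j|\leq3A_j/k_j$.

Apply \eqref{E:loc} to the coordinate functions and to $P_{j-1}$. Using \eqref{E:k2}, we get
$$
\chi_j(z)=z_0,\qquad|\chi_j(w)-w_j|\leq\frac1j,\qquad
|\chi_j(P_{j-1})-P_{j-1}(z_0,w_j)|\leq\frac1j .
$$
In particular $\chi\in\M_x$. By \eqref{E:f} and \eqref{E:z0}, the polynomials $P_{j-1}$ converge uniformly to $f$ on $\overline D\cap\{z=z_0\}$. Together with \eqref{E:wj}, this shows that
$$
\chi_j(P_{j-1})\to f(x).
$$
Next, \eqref{E:loc} with $c=0$ and \eqref{E:f} give
$$
|\chi_j(f-P_j)|\leq A_j\sum_{i>j}2^{-i-10}/A_{i-1}\leq2^{-j}.
$$
Finally $f_j\circ\tau_j=e^{-M_j}(\alpha/|\alpha|)\,e^{\zeta}$, so that by (a)
$$
|\chi_j(f_j)-\alpha|\leq e^{-M_j}/j .
$$
Since $f=P_{j-1}+f_j+(f-P_j)$, we conclude that $\chi_j(f)\to f(x)+\alpha$. This proves \eqref{E:claim}. The value $\alpha=0$ is attained as well, because $\hat f(\M_x)$ is compact. Theorem \ref{T:1} is proved.

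We turn to Corollary \ref{C:1}. By \eqref{E:f} we have $|f|\leq2^{-10}$ on $\overline D\cap\{|z|<\frac12\}$. Hence $|g|\geq e^{-3}-2^{-9}>0$ on $D'$. The theorem provides $\chi\in\M_x$ with $\chi(z)=\chi(g)=0$. This proves (2), and also (1), since $g$ is invertible in $H^\infty(D')$.

Suppose that $1/(zg)=g'-g''$ as in (3). Then the functions $1/g-zg'$ on $D'$ and $-zg''$ on $D''$ agree on the overlap, and so define some $g_2\in H^\infty(D)$. The function $g_1=(1-gg_2)/z$ is bounded on $D''$ and equals $gg'$ on $D'$. Thus $g_1\in H^\infty(D)$, which contradicts (2).

\section{The second counter-example}\label{S:5}

We now spread the wells densely through the unit disc, so that no Levi-flat piece of the boundary survives.

\begin{Thm}\label{T:2}
There are a smooth bounded pseudoconvex domain $D$ of the form \eqref{E:D}, whose boundary contains no analytic disc, and a function $f\in H^\infty(D)$, with the following property. For all $x$ in a subset of $bD$ of positive surface measure, $f$ has a limit $f(x)$ at $x$, and \eqref{E:main} holds.
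\end{Thm}

Only the placement and depth of the wells differ from Section \ref{S:3}. Let $V_1,V_2,\dots$ be open discs forming a base for the topology of the unit disc.

At stage $j$, let $G_j$ be the unit disc with the closures of all the earlier discs removed. Choose $0<\gamma_j<\frac14$ so small that the closed discs $\overline B(a,(1+\gamma_j)r_i)$, for $a\in E_i$ and $i<j$, are disjoint and lie in $|z|<1-\gamma_j$. Let $U_j$ be what remains of $\{|z|<1-\gamma_j\}$ when these are removed. Choose $M_j$ as in (i), but now put
$$
d_j=
\begin{cases}
M_j&\text{on the outer circle},\\
M_j-i&\text{on the circles around the points of } E_i,\ i<j .
\end{cases}
$$

Carry out (ii) with these data. If $V_j$ meets $G_j$, add to $E_j$ one further point $a\in V_j\cap G_j$ off the boundary of $U_j$, and set $d_j(a)=M_j-j$. This point is used in forming $u_j$ and the later stages, and is ignored in the definition of $\A(E_j)$.

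In (iii), take $r_j\leq2^{-j}$ so small that the closed discs $\overline B(a,r_j)$, $a\in E_j$, are disjoint and lie in $G_j$, and that
\begin{equation}\label{E:r}
\frac{2\pi j\,\#E_j}{\log(1/r_j)}\leq2^{-j-1}.
\end{equation}
Steps (iv) and (v), and the definitions of $\varphi$, $f$ and $D$, are unchanged. The discs of all the stages are again disjoint, and $G_j$ misses the earlier ones. So \eqref{E:low}, \eqref{E:up} and \eqref{E:f} remain valid, and $f\in H^\infty(D)$.

We first check that $bD$ contains no analytic disc. Every $V_j$ meets a disc of some stage, and $\Delta\varphi>0$ on each such disc. Also $w\neq0$ at the boundary points with $|z|\leq1$. So the form \eqref{E:levi} is positive definite on $bD$, except over a closed nowhere dense set of values of $z$. On an analytic disc in $bD$ this form vanishes on the tangent vectors. By the open mapping theorem $z$ is then constant on the disc. Hence $|w|$ is constant too, and the disc is a point.

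Next we find many points that satisfy \eqref{E:z0}. For $|z|<1$ let
$$
\Phi(z)=\sum_{i\geq1}\ \sum_{a\in E_i} i\,\frac{\log(2/|z-a|)}{\log(1/r_i)} .
$$
Each term is positive, and the integral of $\log(2/|z-a|)$ over the unit disc is at most $2\pi$. So by \eqref{E:r} the integral of $\Phi$ is at most $\frac12$. The set
$$
K=\{z:\ |z|<\tfrac12,\ \Phi(z)<1\}
$$
therefore has area at least $\frac\pi4-\frac12>0$. The part of $bD$ over $K$ has positive surface measure.

Let $z_0\in K$. Since each term of $\Phi(z_0)$ is less than $1$,
\begin{equation}\label{E:far}
|z_0-a|>2r_i\qquad\text{for all } a\in E_i,\ i\geq1 .
\end{equation}
This gives the first two conditions in \eqref{E:z0}. For the third, consider the sum of the terms of $\Phi$ with $i<j$. It is non-negative and harmonic near $\overline{U}_j$, and it is at least $i$ on the circles around the points of $E_i$. So it dominates $M_j-d_j$ on the boundary of $U_j$, and the maximum principle gives $M_j-h_j(z_0)\leq\Phi(z_0)<1$.

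Thus \eqref{E:z0} holds. The argument of Section \ref{S:4} now yields the second half of \eqref{E:main} at every $x\in bD$ over $K$, with $f(x)=\sum f_j(x)$.

It remains to show that $f$ is continuous at these points. Fix $N$, and call a disc $B(a,r_j)$ {\em deep} if $j>N$ and $d_j(a)\geq M_j-N$. The center of a deep disc either has modulus at least $\frac34$, or lies within $\frac54r_i$ of a point of $E_i$ with $i\leq N$. By \eqref{E:far} these centers stay a positive distance from $z_0$. The radii $r_j$ tend to $0$, and $z_0$ is in none of the closed discs. So some neighborhood $W$ of $z_0$ meets no deep disc. By \eqref{E:f},
$$
|f-P_N|\leq2^{-N}+e^{2-N}\qquad\text{on } \overline D\cap\{z\in W\}.
$$
As $N$ is arbitrary, $f$ is continuous at every point of $\overline D$ over $z_0$. This proves Theorem \ref{T:2}.

We end by observing that the absence of analytic discs cannot be strengthened to property (P). Recall that (P) asks, for each $C$, for a smooth plurisubharmonic function on $\overline D$ with values in $[0,1]$ whose complex Hessian is at least $C$ on $bD$.

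\begin{Prop}\label{P:2}
Let $D\subset\C^n$ be a smooth bounded pseudoconvex domain with property {\rm (P)}, and let $x\in bD$. Then
$$
|\chi(f)|\leq\limsup_{y\to x}|f(y)|\qquad\text{for all } f\in H^\infty(D),\ \chi\in\M_x .
$$
In particular, if $f$ has a limit at $x$, then $\hat f$ is constant on $\M_x$.
\end{Prop}

\begin{proof}
We combine known results. By \cite{S3}, $\overline D$ has a basis of pseudoconvex neighborhoods, and each continuous real function on $bD$ is a uniform limit there of continuous plurisubharmonic functions defined near $\overline D$. By \cite{Br}, a continuous plurisubharmonic function on a pseudoconvex domain is a locally uniform limit of functions $\max_i N^{-1}\log|g_i|$, with $N$ a positive integer and finitely many holomorphic $g_i$.

It suffices to show that $|\chi(f)|\leq1$ if $|f|\leq1$ on $D\cap V$ for some neighborhood $V$ of $x$. Take $C\geq1$ with $|f|\leq C$ on $D$. Take a continuous $v\leq0$ on $bD$ with $v(x)=0$ and $v\leq-\log C$ outside $V$. Given $\epsilon>0$, the results just quoted provide $N$ and a function $g$, holomorphic near $\overline D$, such that $|g(x)|\geq e^{-\epsilon N}$ and $|g|\leq e^{N(v+\epsilon)}$ on $bD$.

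By the maximum principle $|f^Ng|\leq e^{\epsilon N}$ on $D$. By the theorem of Hakim and Sibony, $\chi(g)=g(x)$. Hence $|\chi(f)|\leq e^{2\epsilon}$, and we let $\epsilon\to0$.
\end{proof}

\end{document}
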